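\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\HH}{\mathbf H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\sn}{\mathrm{sn}}

\title[Tautological classes on powers of the universal K3 surface]{Vanishing and socle for tautological Chow classes on powers of the universal K3 surface}
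\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Looijenga's theorem, in the Chow ring, for all fibre powers of the universal K3 surface. Over any moduli space of lattice polarized K3 surfaces of dimension $d\geq 16$, the tautological ring of the $n$th power is one-dimensional in degree $2n+d-2$ and zero in higher degrees. We also show that for $d\geq 11$ every K3 surface of Picard number $20$ has class zero in the rational Chow group of the moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal C_g^n$ be the $n$th fibre power of the universal curve over $\mathcal M_g$. Looijenga \cite{Loo} proved that its tautological ring is zero above degree $g-2+n$, and at most one-dimensional in that degree. His theorem holds in the Chow ring, and for every $n$.

Now let $\Lambda$ be a primitive sublattice of signature $(1,19-d)$ in the K3 lattice, and let $M_\Lambda$ be the $d$-dimensional moduli space of $\Lambda$-polarized K3 surfaces. The spaces $\F_g$ of quasi-polarized K3 surfaces are the case $d=19$. Larger lattices $\Lambda'$ give Noether--Lefschetz loci $M_{\Lambda'}\to M_\Lambda$. Their classes generate the \emph{tautological ring} $R^\bullet(M_\Lambda)\subset \CH^\bullet_\Q(M_\Lambda)$, which contains the Hodge class $\lambda$. Let $f\colon\X_\Lambda\to M_\Lambda$ be the universal surface. Pandharipande and Yin \cite{PY} showed that all kappa classes lie in $R^\bullet(M_\Lambda)$, and they defined tautological rings $R^\bullet(\X_\Lambda^n)$ of the fibre powers. These are generated by the push-forwards from all $\X^n_{\Lambda'}$ of products of diagonals, universal divisor classes from $\Lambda'$, classes $c_2(T_f)$, and tautological classes from the base.

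Van der Geer and Katsura \cite{GK} showed that $\lambda^{17}\neq 0=\lambda^{18}$ on $\F_g$. Petersen \cite{Pet} used intersection cohomology to prove that all of $R^{18}(\F_g)$ and $R^{19}(\F_g)$ vanishes in cohomology, and raised the question of the dimension in degree $17$. Oprea and Pandharipande conjectured that $R^{d-2}(M_\Lambda)\cong\Q$ and $R^{d-1}(M_\Lambda)=R^d(M_\Lambda)=0$ for $d>3$; see \cite{COP}. This was verified for elliptic K3 surfaces \cite{CK} and for $\F_2$ \cite{COP} by computing the entire Chow ring.

In this note we prove that, in the Chow ring and for every $n\geq 0$,
\begin{align*}
R^i(\X_\Lambda^n)&=0 \quad\text{for } i>2n+d-2, &&\text{if } d\geq 14,\\
R^{2n+d-2}(\X^n_\Lambda)&\cong\Q, &&\text{if } d\geq 16.
\end{align*}
Here, as in \cite{PY}, a Noether--Lefschetz locus is attached to a fixed embedding of $\Lambda'$ in the K3 lattice. The definition in \cite{Pet} does not fix the embedding. Its loci are therefore finite unions of ours, and they generate a subring $\bar R^\bullet(M_\Lambda)$. For this subring we prove the vanishing for $d\geq 11$ and the whole Oprea--Pandharipande conjecture for $d\geq 13$. We do not treat smaller $d$; see Remark \ref{range}. We also prove that for $d\geq 11$ each \emph{individual} K3 surface of Picard number $20$ has class zero in $\CH_0(M_\Lambda)_\Q$, with any level structure.

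The generating series of the cycles in question is a Siegel modular form whose weight is small compared to its genus. Such forms tend to be theta series of definite quadratic forms. Ours has the local invariants of a form of signature $(d,2)$, so it is incoherent in Kudla's sense, and this forces it to vanish. To recognize theta series we raise the genus by residues of Eisenstein series until the forms become singular. This idea is due to Weissauer \cite{Wei}, and is related to the results of Kudla and Rallis \cite{KR} on poles of $L$-functions. We rely on the endoscopic classification \cite{Art,GI,Mok}. For individual points we also use Raum's recent proof of the unitary Kudla conjecture \cite{Rau}.

\section{Special cycles}

All Chow groups have rational coefficients. Let $L$ be $\Lambda^\perp$ with the sign of the form reversed, so that $V=L\otimes\Q$ has signature $(d,2)$. Put $m=d+2$ and $k=m/2$, and write $\HH$ for the hyperbolic plane. Let $D$ be the space of oriented negative planes in $V_\R$, and let $\Gamma\subset \OO(L)$ be the subgroup acting trivially on $L^\vee/L$. As in \cite{PY} we identify $M_\Lambda$ with $\Gamma\backslash D$; relations proved on this quotient pull back to the moduli stack.

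The Noether--Lefschetz loci are the spaces $M_U=\Gamma_U\backslash D_U$. Here $U\subset V$ is positive definite, $\Gamma_U$ is its pointwise stabilizer, and $D_U$ consists of the planes orthogonal to $U$. By the excess intersection formula, $R^\bullet(M_\Lambda)$ is spanned by the classes $\lambda^i[M_U]$. We first recall the induction of van der Geer and Katsura, choosing the divisors so that it works in the Chow ring.

\begin{lem}\label{lambda}
If $U^\perp$ has Witt index $2$, for instance if $\dim M_U\geq 5$, then $\lambda^{\dim M_U-1}=0$ on $M_U$. If $P$ is a congruence ball quotient attached to an isotropic hermitian space over an imaginary quadratic field, then $\lambda^{\dim P}=0$ on $P$.
\end{lem}

\begin{proof}
We may pass to finite covers. If $U^\perp=\HH^2$, then $M_U$ is covered by products of open modular curves, on which $\lambda=0$. Otherwise choose a lattice vector of norm $t>0$ in $U^\perp$ whose complement has Witt index $2$. By \cite[Theorem 1.1]{Bru} there is a Borcherds product of nonzero weight whose divisor involves only vectors of norm $tp^2$, with $p$ a prime not dividing the level. These vectors have isometric complements, and we conclude by induction. For $P$, restrict such Borcherds products from the underlying quadratic space and descend in the same way to open modular curves.
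\end{proof}

For a quadratic space $Y$, let $\omega_{Y,g}$ be the Weil representation of $G_g=\mathrm{Mp}_{2g}$ on the Schwartz space $S(Y^g)$. The Siegel Levi subgroup acts by $\varphi(x)\mapsto\chi_Y(\det a)|\det a|^{\dim Y/2}\varphi(xa)$, where $\chi_Y$ includes the Weil index if $\dim Y$ is odd. Write $V_f=V\otimes\A_f$.

Let $\ell\colon \CH^r(M_\Lambda)\to\C$ be a linear map. For a $\Gamma$-invariant $\varphi\in S(V_f^r)$ put
\[
F(\varphi)=\sum_{x\in\Gamma\backslash V^r}\varphi(x)\,\ell\bigl((-\lambda)^{r-\dim\langle x\rangle}[M_{\langle x\rangle}]\bigr)\,q^{T(x)}.
\]
The sum runs over tuples with positive definite (possibly zero) span $\langle x\rangle$, and $T(x)$ is half the Gram matrix. Extend $F$ to all $\varphi$ by averaging over $\Gamma$. The following was conjectured by Kudla.

\begin{thm}[Borcherds, Zhang, Bruinier--Raum \cite{Bor,Zha,BR}]\label{modular}
The series $F(\varphi)$ is a holomorphic Siegel modular form of genus $r$ and weight $k$. The map $F$ is $G_r(\A_f)$-equivariant.
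\end{thm}

\begin{lem}\label{coeff}
If $\dim M_U\geq 1$ and $\dim U\leq r$, then $\lambda^{r-\dim U}[M_U]$ is a coefficient of the above series of cycles for some $\varphi$. The group $\bar R^r(M_\Lambda)$ is spanned by the coefficients for the characteristic functions $1_{\mu+L^r}$, $\mu\in(L^\vee/L)^r$.
\end{lem}

\begin{proof}
Let $x$ be a basis of $U$. Choose a compact open $C\subset\Spin(V)(\A_f)$ whose rational points map to $\Gamma$. The set $Cx$ is compact and open among the adelic tuples with the same Gram matrix. Since $U^\perp$ is indefinite of dimension at least $3$, its spinor norm is surjective. So every rational tuple in $Cx$ lies in $\Spin(V)(\Q)x$. By strong approximation for $\Spin(U^\perp)$, it lies in $\Gamma x$. Thus a Schwartz function isolates the orbit of $(0,x)$.

Next, tuples $x\in\mu+L^j$ with $T(x)=T>0$ correspond to embeddings, not necessarily primitive, of a fixed lattice $\Lambda_{T,\mu}\supset\Lambda$ into the K3 lattice which extend that of $\Lambda$. So the coefficient is the sum of the loci of \cite{Pet} attached to the overlattices of $\Lambda_{T,\mu}$. Every $\Lambda'$ is some $\Lambda_{T,\mu}$, so by induction on the discriminant these loci and these coefficients have the same span. Together with their multiples by powers of $\lambda$, the coefficients span a ring, again by the excess intersection formula.
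\end{proof}

\section{Modular forms of small weight}

We use four standard facts. Let $\Phi$ be the Siegel operator, that is, the constant term along the Klingen parabolic subgroup, whose Levi subgroup is $\GL_1\times G_{g-1}$.

\begin{enumerate}[(A)]
\item An automorphic form on $G_g$ whose cuspidal components lie on Levi subgroups $\GL_1^t\times G_{g-t}$ is square integrable if and only if each of its normalized exponents $(x_1,\dots,x_t)$ has all partial sums $x_1+\dots+x_i$ negative \cite[I.4.11]{MW}. For a holomorphic form of highest weight $w_1\geq\dots\geq w_g$, the exponents have the form $(w_g-g,\dots,w_{j+1}-j-1)$, where $j$ is the rank of a nonzero Fourier coefficient at some cusp.

\item If a nonzero square integrable form has archimedean $K$-type $w$ and infinitesimal character $\nu$, then $\sum\nu_i^2\leq\sum(w_i-i)^2$, with equality exactly when it is holomorphic. This is Parthasarathy's inequality.

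\item Over $\Q_p$, the Klingen Jacquet module of $\omega_{Y,g}$ has the quotient $\chi_Y|\cdot|^{\dim Y/2-g}\otimes\omega_{Y,g-1}$. The kernel is zero if $Y$ is anisotropic. If $Y=Y'\oplus\HH$, it is a multiple of $\omega_{Y',g-1}$ as a $G_{g-1}$-module \cite{Kud}. This has two consequences.

(C1) Every irreducible $G_{g-1}$-quotient of this Jacquet module is a quotient of $\omega_{Y,g-1}$, because $\omega_{Y',g-1}$ is a quotient of $\omega_{Y,g-1}$.

(C2) If the Witt index of $Y$ is less than $g$, then by iteration every irreducible unramified subquotient of $\omega_{Y,g}$ has $\chi_Y|\cdot|^{\dim Y/2-g}$ in its cuspidal support.

\item An irreducible square integrable automorphic representation of $G_g$ has, at almost all primes, the Satake eigenvalues of a parameter $\psi=\boxplus_i\,\tau_i[b_i]$ \cite{Art,GI}. The $\tau_i$ are self-dual cuspidal representations of general linear groups, and $\tau[b]$ is the sum of the twists of $\tau$ by $|\cdot|^{(b-1)/2},\dots,|\cdot|^{(1-b)/2}$. The dimension of $\psi$ is $2g$ for genuine representations and $2g+1$ otherwise. The $b_i$ with $\dim\tau_i=1$ all have the parity of $\dim\psi$. We normalize $\psi$ by a quadratic twist, so that an inducing character $\chi_V|\cdot|^z$ contributes the eigenvalues $p^{\pm z}$.
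\end{enumerate}

Write $\sn$ for the spinor norm. In the rest of this section $e\geq 0$, $r=d-e$ and $d\geq 4e+5$.

\begin{prop}\label{theta}
Let $\pi$ be an irreducible square integrable automorphic representation of $G_r$, generated by holomorphic forms of weight $k$ whose Fourier coefficients of rank at most $e+1$ vanish at all cusps. Suppose that $\pi_f$ is a quotient of $S(V_f^r)$. Then there is an odd quadratic Dirichlet character $\eta$ with the following properties, in which $V'$ denotes positive definite rational quadratic spaces of dimension $d$ with $\chi_{V'}=\eta\chi_V$.
\begin{enumerate}[\rm (i)]
\item For some $V'$, every $\pi_p$ is a quotient of $\omega_{V'_p,r}$.
\item The space $\pi$ is contained in a finite sum of theta lifts of automorphic representations $\sigma$ of groups $\OO(V')$, such that every $\sigma_p\otimes(\eta_p\circ\sn)$ is a quotient of $S((V'_p)^e)$ as a representation of $\SO(V'_p)$.
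\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the parameter.} Let $\psi$ be the parameter of $\pi$, and put $a=2r+1-m$. By (C2), $p^{(a-1)/2}$ is an eigenvalue of $\psi$ for almost all $p$. The eigenvalues of each $\tau_i$ have absolute value strictly between $p^{-1/2}$ and $p^{1/2}$ \cite{JS}. So the sum $\tau$ of the $\tau_i$ with $b_i\geq a$ has the eigenvalue $1$ at almost all primes. The inequality $d\geq4e+5$ says that $3a>2r+1$, so $\dim\tau\leq 2$. By strong multiplicity one, $\tau$ is $1$ or the sum of $1$ and its own central character.

Hence the largest $b_i$ belongs to a summand $\eta[b]$ with $\eta$ a quadratic character. Take $\eta=1$ if possible; otherwise $b\geq a+2$, by parity. Put $\kappa=k$ if $\eta$ is even and $\kappa=k-1$ if $\eta$ is odd. For $g\geq r$ put $s_g=(b+1)/2+g-r$. In either case
\begin{equation}\label{sg}
s_g\geq g+1-\kappa.
\end{equation}

\emph{Step 2: raising the genus.} We construct irreducible square integrable representations $\pi_g$ of $G_g$ for $g\geq r$, with $\pi_r=\pi$ and $\Phi\pi_{g+1}=\pi_g$, such that:
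\begin{itemize}
\item $\pi_g$ is generated by holomorphic forms of weight $w=(k^r,\kappa^{g-r})$;
\item its parameter $\psi_g$ is $\psi$ with $\eta[b]$ replaced by $\eta[b+2(g-r)]$;
\item every coordinate $x$ of every exponent of $\pi_g$ satisfies $-s_g<x<s_g-1$.
\end{itemize}
For $g=r$ the last condition holds, since $k-r\leq x\leq k-e-3=r-k-1$ by (A).

Given $\pi_g$, consider an Eisenstein series $\E(s)$ on $G_{g+1}$ induced from $\eta\chi_V|\cdot|^s\otimes\pi_g$, with archimedean section in the $K$-type $(w,\kappa)$. The archimedean component of $\pi_g$ embeds in the principal series with exponents $w_i-i$, and $(w,\kappa)$ occurs once in the resulting principal series of $G_{g+1}$. So the archimedean intertwining operator acts on this $K$-type by a product of rank one factors. With $\delta_i=w_i-\kappa\in\{0,1\}$, this product is, up to a nowhere vanishing entire function,
\[
\frac{\Gamma(s)}{\Gamma(\frac{s+1+\kappa}2)\Gamma(\frac{s+1-\kappa}2)}
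\prod_{i=1}^g\prod_{\pm}\frac{\Gamma\bigl(\frac{s\pm(w_i-i)+\delta_i}2\bigr)}{\Gamma\bigl(\frac{s\pm(w_i-i)+\delta_i+1}2\bigr)}.
\]
The factors with the minus sign telescope to $\Gamma(\frac{s+1-\kappa}2)/\Gamma(\frac{s+g+1-\kappa}2)$. After cancellation, all arguments are positive at $s=s_g$, by \eqref{sg}. So the product is finite and nonzero there.

The places outside a large finite set $S$ contribute
\[
L^S(s,\eta\otimes\psi_g)/L^S(s+1,\eta\otimes\psi_g),
\]
multiplied by $\zeta^S(2s)/\zeta^S(2s+1)$ if $m$ is odd. Since $b$ is maximal, at $s=s_g$ every cuspidal $L$-function in the numerator is evaluated at a point $\geq 1$, where it does not vanish, and one of them is $\zeta^S$ at $1$. The denominator converges absolutely. At the primes in $S$ choose sections on which the local operators do not vanish at $s_g$. Then $\E(s)$ has a pole at $s_g$. Let $\Psi$ be its leading Laurent coefficient.

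The exponents of $\E(s)$ arise by inserting $s$ or $-s$ into an exponent of $\pi_g$. The terms with $s$ inserted are given by absolutely convergent intertwining integrals, because $s_g-x>1$. They have no pole. So the exponents of $\Psi$ arise by inserting $-s_g$, and $\Psi$ is square integrable by (A). Now (B) gives $s_g^2\leq(g+1-\kappa)^2$. Thus equality holds in \eqref{sg}, and $\Psi$ is holomorphic.

Let $\pi_{g+1}$ be an irreducible summand of the representation generated by $\Psi$. It has the three required properties. It is holomorphic and not cuspidal, so its Klingen constant term is nonzero, with $\GL_1$-exponent $\kappa-g-1=-s_g$. The Klingen constant term of $\E(s)$ has three parts, with $\GL_1$-exponents $s$, $x$ and $-s$, and the last one takes values in $\pi_g$. Since $x>-s_g$, we get $\Phi\pi_{g+1}=\pi_g$.

Equality in \eqref{sg} leaves two cases. Either $\eta=1$ and $b=a$, or $\eta$ is odd and $b=a+2$.

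\emph{Step 3: theta series.} For large $g$, every holomorphic form of weight $(k^r,\kappa^{g-r})$ is a sum of theta series, with harmonic coefficients, of positive definite spaces $V'$ of dimension $2\kappa$ \cite{Fre,How}. Decomposing the theta kernels on the compact adelic quotients, we see that $\pi_g$ lies in a finite sum of theta lifts of automorphic representations $\sigma$ of groups $\OO(V')$. If $\psi_\sigma$ denotes the Satake eigenvalues of $\sigma$, those of its lift are
\[
(\chi_{V'}/\chi_V)\otimes\bigl(\psi_\sigma\boxplus 1[2g+1-2\kappa]\bigr)
\]
by \cite{Ral}. We may discard the terms for which this differs from $\psi_g$. Comparing the largest eigenvalues gives $\chi_{V'}=\eta\chi_V$, and then $\eta\otimes\psi_\sigma$ is $\psi$ with $\eta[b]$ removed.

Applying $\Phi^{g-r}$, we find that $\pi$ lies in the sum of the theta lifts of the same $\sigma$ to $G_r$. Moreover, the lifts to $G_g$ are square integrable by (A), so $\pi_g$ is a quotient of one of them. By (C1), for one $V'$ every $\pi_p$ is a quotient of $\omega_{V'_p,r}$.

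Suppose that $\eta=1$. Then $V'$ and $V$ have the same dimension and discriminant. By the conservation relation \cite{SZ}, $\pi_p$ can occur for two spaces in different Witt towers with the same character only if their dimensions add up to at least $4r+4$. As $2m<4r+4$, we get $V'_p\cong V_p$ for all $p$. But the signatures $(m,0)$ and $(m-2,2)$ have different Hasse invariants. This contradicts the product formula.

So $\eta$ is odd and $\dim V'=d$, which proves (i). Now $\eta\otimes\psi_\sigma$ consists of $1[a]$ and summands with $b_i<a$. Hence $L^S(s,\sigma\otimes\eta)$ has a pole at $s=(a+1)/2=d/2-e$. By \cite[Theorem 1.1]{GJS}, a pole at this point implies that a twist of $\sigma\otimes(\eta\circ\sn)$ by a character trivial on $\SO(V')(\A)$ has nonzero theta lift to $G_e$. This proves (ii).
\end{proof}

The remaining theta series are excluded by their level. We use that a primitive nondegenerate sublattice of corank $c$ in the $p$-adic K3 lattice has a unimodular summand of rank at least $22-2c$.

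\begin{prop}\label{key}
Suppose that $\ell\colon\CH^r(M_\Lambda)\to\C$ kills $\lambda^{r-\dim U}[M_U]$ whenever $\dim U\leq e+1$.
\begin{enumerate}[\rm (a)]
\item If $d\geq e+10$, then $F(1_{\mu+L^r})=0$ for all $\mu$.
\item If $d\geq 2e+12$, then $F=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The exponents of $F(\varphi)$ are $(k-r,\dots,k-j-1)$ with $j\geq e+2$, and their partial sums are negative. So the image of $F$ is square integrable and decomposes into representations $\pi$ as in Proposition \ref{theta}. Let $F_\pi$ be the projection of $F$ to one of them.

(a) Suppose that $F_\pi(1_{\mu+L^r})\neq0$, and let $p$ be a prime at which $\eta$ ramifies. As $2d-18\geq 2e+2$, we can write $L_p=L_0\oplus L_1$ with $L_0$ unimodular of rank $2e+2$. Put $Y=(L_1\otimes\Q_p)\oplus(-V'_p)$. It has dimension $2r$, and $\chi_Y$ is ramified, so its Witt index is $r-1$.

The unitary representation $\pi_p$ is a quotient of both $\omega_{V_p,r}$ and $\omega_{V_p',r}$. This gives an invariant functional on $\omega_{L_0\otimes\Q_p,r}\otimes\omega_{Y,r}$ which is nonzero on $1_{L_0^r}\otimes\omega_{Y,r}$. The function $1_{L_0^r}$ is fixed by $\mathrm{Sp}_{2r}(\Z_p)$. Hence $\omega_{Y,r}$ has an unramified irreducible subquotient, contradicting (C2).

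(b) Let $K=\prod K_p$, where $K_p\subset\SO(L_p)$ is the subgroup acting trivially on the discriminant group. The spinor norms of $K_p$ are units. By strong approximation, the closure of $\Gamma$ contains the kernel of $\sn$ on $K$. Moreover, $L$ splits off a hyperbolic plane \cite[Corollary 1.13.5]{Nik}, so $\Gamma\cap K$ contains an element of spinor norm $-1$. Therefore a $\Gamma$-invariant $\varphi$ is a sum of functions on which $K$ acts by $\chi\circ\sn$, with $\chi$ an \emph{even} quadratic character of $\hat\Z^\times$.

Suppose that $F_\pi\neq 0$. Then it is nonzero on one such eigenspace. Since $k\geq r/2$, some nonsingular Fourier coefficient $a_T\circ F_\pi$ is nonzero on it too \cite{Fre}. This functional depends only on the restriction of $\varphi$ to $\{x\in V_f^r:T(x)=T\}$. So we can choose $\varphi$ in the eigenspace, with $a_T(F_\pi(\varphi))\neq0$, whose restriction is supported on a single orbit $Kx$.

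Fix any prime $p$. As $2d-22-2e\geq2e+2$, the lattice $\langle x_p\rangle\cap L_p$ has a unimodular summand $U_0$ of rank $2e+2$. Using the basis $x_p$, we regard $\SO(U_0)\subset K_p$ also as a subgroup of $\SO(T)\subset\GL_r\subset G_r$. The function
\[
h\longmapsto a_T(\pi(h)F_\pi(\varphi)),\qquad h\in\SO(T)(\Q_p),
\]
is nonzero and transforms on the right by $\chi_p\circ\sn$ under $\SO(U_0)$. On the other hand, unfolding the $T$th Fourier coefficient of a theta lift shows that it is a sum of functions $h\mapsto\xi(\sigma_p(h)v)$. Here $\sigma$ is as in Proposition \ref{theta}(ii), $\SO(T)$ is embedded in $\SO(V')$, and $\xi$ is a linear functional on $\sigma_p$.

It follows that some nonzero function in $S((V'_p)^e)$ transforms by $(\chi\eta)_p\circ\sn$ under $\SO(U_0)$. Let $y$ be a point of its support. The lattice $y^\perp\cap U_0$ has corank at most $e$ in $U_0$, so it contains a unimodular plane. The special orthogonal group of this plane fixes $y$, and its spinor norms include all units. So $\chi\eta$ is trivial on $\Z_p^\times$. As $p$ was arbitrary, $\chi=\eta$. But $\chi$ is even and $\eta$ is odd.
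\end{proof}

\section{Divisors and the Hodge class}

For cycles of dimension two, the hypothesis of Proposition \ref{key} requires an argument.

\begin{prop}\label{divisor}
If $d\geq9$, then $\lambda^{d-3}[M_U]\in\Q\lambda^{d-2}$ for every Noether--Lefschetz divisor $M_U$ in $M_\Lambda$.
\end{prop}

\begin{proof}
Put $r=d-2$, so that $k=(r+4)/2>5$. If the statement fails, choose $\ell$ which kills $\lambda^r$ but not $\lambda^{r-1}[M_U]$. Then $\Phi^{r-1}F(\varphi)=\alpha(\varphi(0,\cdot))$, where $\alpha$ is a nonzero equivariant map from $S(V_f)$ to cusp forms of weight $k$ on $G_1$. Let $\tau$ be a cuspidal representation in which $\alpha$ has a nonzero component. We shall show that a certain Eisenstein series attached to $\tau$ is holomorphic, and then that it is not.

Call an equivariant map $\beta\colon S(V_f)\to\tau_f$ \emph{liftable} if there is an equivariant map $F'$ from $S(V_f^r)$ to holomorphic forms of weight $k$, such that the only cuspidal component of $F'(\varphi)$ is $\Phi^{r-1}F'(\varphi)=\beta(\varphi(0,\cdot))$. Decompose $F$ by cuspidal support \cite[III.2.6]{MW} and average over a small compact open subgroup of $\OO(V)(\A_f)$. This shows that the smooth liftable maps form a nonzero $\OO(V)(\A_f)$-module. By Howe duality \cite{GT}, it contains the unique irreducible submodule of the module of all smooth maps. At every prime we are in the stable range. So by \cite{Li89} this submodule is spanned by the maps
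\[
\beta_{\varphi',\phi}(\varphi)=\int_{\SL_2(\A_f)}\langle\varphi,\omega(h)\varphi'\rangle\,\tau(h)\phi\,dh,\qquad \varphi'\in S(V_f),\ \phi\in\tau_f.
\]

Let $\E^{\mathrm S}(s)$ be the Siegel Eisenstein series on $G_{r+1}$ whose section has scalar weight $k$ at infinity and comes, at $s=1$, from $\varphi\otimes\varphi'\in S(V_f^{r+1})$. This section is incoherent, so $\E^{\mathrm S}$ is regular at $s=1$ \cite{KR,Ich}. Restrict to $G_r\times G_1$ and integrate against a cusp form of weight $k$ in the second variable. By the pullback formula \cite{Gar}, we obtain an Eisenstein series $\E(s)$ on $G_r$ induced from $\chi_V|\det|^s\otimes\tau$ on $\GL_{r-1}\times G_1$. With the usual conjugations of the doubling method, its section at $s=1$ is a multiple of $\beta_{\varphi',\phi}(\varphi(0,\cdot))$. This section is the only cuspidal component of some holomorphic form $F'(\varphi)$.

We claim that $\E(1)-F'(\varphi)$ is square integrable. The section has exponent
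\[
(x_1,\dots,x_{r-1})=(4-k,5-k,\dots,k-2).
\]
The other terms in the constant term of $\E(1)$ have as exponents the shuffles of $(x_1,\dots,x_{r-1-t})$ with $(-x_{r-1},\dots,-x_{r-t})$, for $t\geq1$. The $i$th partial sum of the first sequence is $i(i-r+3)/2\leq(r-2)/2$. Each nonempty partial sum of the second is at most $-r/2$. So all partial sums of a shuffle are negative, unless it begins with $x_1,\dots,x_{r-3}$.

These exceptional terms come from the Weyl group of $G_3$. They are the non-identity terms in the constant term of a Klingen Eisenstein series of genus $3$ and weight $k$. That series converges absolutely, since $k>5$, and is therefore holomorphic. So the exceptional terms vanish, and the claim follows from (A). By (B), $\E(1)$ is holomorphic, for all choices of $\varphi$, $\varphi'$ and $\phi$.

Now apply the lowering operator $X$ in the first diagonal variable. It sends the archimedean section of $\E^{\mathrm S}$ to a nonzero multiple of $(s-1)$ times the section of weight $(k-2,k^r)$ in the $K$-type $(k^r,k-2)$. Thus $X\E^{\mathrm S}(1)$ is a residue of a Siegel Eisenstein series. Write $V=V^0\oplus\HH^2$, with $V^0$ positive definite of dimension $r$. By the first term identity \cite{KR,Ich}, the residue at $s=1$ maps the sections coming from $V$ onto the space of theta integrals of $V^0$.

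The $K$-type $(k^r,k-2)$ occurs once in the degenerate principal series. It occurs for $V^0$, where the weight vector is the polynomial $P=\det(y_2,\dots,y_{r+1})^2$ in the Fock model. So the forms $X\E^{\mathrm S}(1)$ span the theta integrals of $V^0$ with archimedean vector $P$. Since $X\E(1)=0$, all these theta integrals pair to zero with our cusp forms.

This is impossible. As a quadratic polynomial in $y_{r+1}$, $P$ has nonzero harmonic part. The pairing therefore consists of lifting the cusp form to $\OO(V^0)$ with harmonic polynomials of degree two, and lifting the result to $G_r$. The first lift is nonzero for suitable finite data, by the Rallis inner product formula \cite{GQT}. Indeed, $r\geq7$, so the local lifts are nonzero and the $L$-value at $r/2-1$ is an absolutely convergent product. The second lift is nonzero because $r=\dim V^0$, as one sees from its nonsingular Fourier coefficients \cite{Ral}. Any nonzero vector of the archimedean local lift may be used here, since that lift is irreducible.
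\end{proof}

\section{K3 surfaces of Picard number twenty}

Lemma \ref{coeff} fails for points, since the coefficients of $F$ are then sums over ideal class groups. To separate the points we use ball quotients.

Let $E$ be an imaginary quadratic field. Let $W=N\oplus W_0$ be a hermitian space over $E$, with $N$ a negative line and $W_0$ positive definite of dimension $4$. Fix a splitting character $\chi_W$ for the Weil representation; it can be chosen to depend only on $E$. Let $p$ be an odd inert prime at which $\chi_W$ is unramified. Let $C=C_pC^p\subset\SU(W)(\A_f)$ be a neat compact open subgroup, with $C_p$ the stabilizer of a self-dual lattice compatible with the decomposition of $W$. With $\mathbf B$ the ball of negative lines, put
\[
P=\SU(W)(\Q)\backslash\mathbf B\times\SU(W)(\A_f)/C.
\]
Let $W_2\subset W_{0,p}$ be spanned by a self-dual summand of rank $2$ of the lattice. The group $C_p\cap\SU(W_2)$ fixes a vertex in the tree of $\SU(W_2)\cong\SL_2(\Q_p)$. Let $C'\subset\SU(W_2)$ be the stabilizer of an adjacent vertex.

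\begin{lem}\label{ball}
We have $\sum_{h\in C'/(C'\cap C_p)}[N,h]=0$ in $\CH_0(P)$.
\end{lem}

\begin{proof}
Let $\ell$ be a functional on $\CH_0(P)$. By \cite{Liu} and \cite[Theorem A]{Rau}, the analogue of Theorem \ref{modular} holds: the generating series is an equivariant map $F$ from $S(W_f^4)^C$ to holomorphic forms of weight $5$ on $\mathrm U(4,4)$.

Choose a basis $y$ of $W_0$ which at $p$ is a basis of the lattice, and let $T$ be its Gram matrix. The group $\SU(W)$ acts simply transitively on the tuples with Gram matrix $T$. Choose $\varphi$ which restricts on these tuples to the characteristic function of $Cy$, and which is the characteristic function of the lattice at $p$. Then
\begin{equation}\label{aT}
a_T(hF(\varphi))=\ell([N,h])\qquad\text{for } h\in\SU(W_{0,p})=\SU(T)(\Q_p).
\end{equation}

By Lemma \ref{lambda}, the Fourier coefficients of rank at most $1$ vanish. In terms of $|\cdot|_E$, holomorphic forms of weight $5$ on $\mathrm U(g,g)$ have exponents $(3-g,\dots,2-j)$. So here the only exponents are $(-1)$ and $(-1,0)$, and $F(\varphi)$ is square integrable. Let $\pi$ be an irreducible summand of the representation it generates, and let $\psi$ be its base change to $\GL_8$ over $E$ \cite{Mok}, twisted by $\chi_W^{-1}$. By the unramified theta correspondence, $\psi$ contains the eigenvalues of $1[3]$ at almost all places. Step 1 of Proposition \ref{theta}, with $a=3$, shows that $\psi$ contains $1[b]$ with $b\geq3$, and that any other summand with $b_i\geq3$ has $\dim\tau_i=1$.

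Suppose that $b$ is maximal among the $b_i$. Then Step 2 applies, with inducing character $\chi_W|\cdot|_E^s$, scalar weight $5$, and $s_g=(b+1)/2+g-4\geq g-2$. The extra unramified factor is $L^S(2s,\epsilon_{E/\Q})/L^S(2s+1,\epsilon_{E/\Q})$. The archimedean factor is
\[
\frac{\Gamma(2s)}{\Gamma(s+3)\Gamma(s-2)}\prod_{i=1}^g\frac1{(s-3+i)(s+3-i)}.
\]
Both are finite and nonzero at $s_g$, and Parthasarathy's inequality reads $s_g^2\leq(g-2)^2$. We obtain square integrable holomorphic representations $\pi_g$ of weight $5$ with $\Phi\pi_{g+1}=\pi_g$.

For large $g$ these have rank $5$. By \cite{Li97}, such a representation is, up to a character, locally everywhere a theta lift from one global hermitian space $W'$ of dimension $5$. This space is positive definite, since $\pi_g$ is holomorphic. The largest Satake eigenvalues show that the character is trivial. As in Step 3, Kudla's filtration and the conservation relation give $W'_v\cong W_v$ at all finite places. This contradicts the product formula, since the determinants have opposite signs at infinity.

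Hence $\psi$ is $1[3]\boxplus\mu[5]$ or $1[3]\boxplus\mu[4]\boxplus\mu'$, with characters $\mu,\mu'$. Since $\pi_p$ is unramified, its Satake parameter is that of $\psi$ at $p$ \cite{Mok,Moe}. In the first case $\pi_p$ is the unramified theta lift from a hermitian space of dimension $3$. Its module $\pi_{p,T}$ of $T$-twisted coinvariants is then zero.

In the second case $\pi_p$ is the theta lift of the unramified Weil representation $\sigma$ of $\mathrm U(W_{0,p})$, that is, of the lift of the trivial character of $\mathrm U(1)$. Then $\pi_{p,T}$ is a quotient of $\sigma^\vee$ as an $\SU(T)$-module. So its restriction to $\SU(W_2)$ is a quotient of a multiple of the Weil representation of $\SL_2(\Q_p)$ on $S(E_p)$. This representation has no nonzero $C'$-fixed vector, since such a function would be supported in $p\mathcal O_{E_p}$ and invariant under translation by $\mathcal O_{E_p}$.

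In both cases the image in $\pi_{p,T}$ of a $C'$-fixed vector is zero. Applying this to $\sum_h hF(\varphi)$ and using \eqref{aT} proves the lemma.
\end{proof}

\begin{thm}\label{points}
Let $V$ be any rational quadratic space of signature $(d,2)$ with $d\geq11$, and let $\Gamma\subset\OO(V)$ be any congruence subgroup. Every point of $\Gamma\backslash D$ given by a rational negative plane $N$ is zero in $\CH_0(\Gamma\backslash D)$. In particular, this holds for every K3 surface of Picard number $20$ in $M_\Lambda$.
\end{thm}

\begin{proof}
It suffices to treat the point $[N,1]$ of $\SO(V)(\Q)\backslash D\times\SO(V)(\A_f)/K$, with $K$ neat. The oriented plane $N$ is a hermitian line over an imaginary quadratic field $E$. Put $U=N^\perp$ and choose a large inert prime $p$. Then $K=\SO(L_p)K^p$ for a unimodular lattice
\[
L_p=N_0\oplus(A\oplus A^*)\oplus U_1,
\]
where $N_0$ spans $N_p$, and $A$, $A^*$ are dual isotropic lattices of rank $3$.

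Choose a lattice $B\supset A$ of index $p$. Its sublattices $A_x$ of index $p$ are the points $x$ of a projective plane over $\mathbf F_p$. Write $A_x=h_xA$ with $h_x\in\SL(B)\subset\SO(U_p)$. The class $u_x=[N,h_x]$ depends only on the lattice $h_xL_p$. We claim that the sum of the $u_x$ over any line is zero.

The $A_x$ on a line are the lattices $A_x'\oplus\Z_pv$, where $B=B_2\oplus\Z_pv$ and $A'_x$ runs over the sublattices of index $p$ in $B_2$. Let $W_2$ be the span of $B_2$ and its dual. We can identify $W_2$ with $B_2\otimes\Q_p^2$, carrying a product of two alternating forms, so that $h_xL_p\cap W_2=A'_x\otimes\Z_p^2$. An embedding $\mathcal O_{E_p}\subset M_2(\Z_p)$ makes $W_2$ hermitian, with $\SU(W_2)=\SL(B_2\otimes\Q_p)$. These $p+1$ lattices are self-dual and form one orbit of $C'=\SL(B_2)$. Adding a self-dual hermitian lattice of rank $2$ inside $U_1$, we obtain a hermitian space of dimension $4$ in $U_p$.

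The standard hermitian space $E^4$ embeds in $U$ as a quadratic space, since $\dim U\geq8+3$. At $p$ it is isomorphic to the space just constructed. By Witt's theorem, an element of $\SO(U_p)$ carries the former to the latter. Approximating this element by a rational one, we find a global hermitian space $W_0\subset U$ in the same position with respect to the finitely many lattices $h_xL_p$. The ball quotient for $W=N\oplus W_0$ maps properly to our Shimura variety by $[z,g]\mapsto[z,gh_{x_0}]$, where $x_0$ is a point of the line. Pushing forward Lemma \ref{ball} proves the claim.

Summing over all lines gives $\sum_yu_y=0$. Summing over the lines through $x$ gives $pu_x+\sum_yu_y=0$. So every $u_x$ vanishes, including $[N,1]$.
\end{proof}

\section{The main result}

\begin{thm}\label{base}
If $d\geq14$, then $R^{d-1}(M_\Lambda)=R^d(M_\Lambda)=0$. If $d\geq16$, then $R^{d-2}(M_\Lambda)=\Q\lambda^{d-2}\neq0$. For $\bar R^\bullet(M_\Lambda)$ the same statements hold for $d\geq11$ and $d\geq13$, respectively.
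\end{thm}

\begin{proof}
Let $e\leq1$. By Lemma \ref{lambda}, every functional on $\CH^{d-e}(M_\Lambda)$ satisfies the hypothesis of Proposition \ref{key}. Together with Lemma \ref{coeff}, part (a) gives $\bar R^{d-1}=\bar R^d=0$ for $d\geq11$, and part (b) gives $R^{d-1}=0$ for $d\geq14$. The group $R^d$ is spanned by $\lambda R^{d-1}$ and by the loci of dimension zero, which vanish by Theorem \ref{points}.

Now let $e=2$. Applying Proposition \ref{divisor} along a chain of Noether--Lefschetz loci gives $\lambda^{\dim M_U-2}[M_U]\in\Q\lambda^{d-2}$ whenever $\dim M_U\geq8$. So Proposition \ref{key} applies to every functional which kills $\lambda^{d-2}$. Thus $\lambda^{d-2}$ spans $\bar R^{d-2}$ for $d\geq13$ and $R^{d-2}$ for $d\geq16$. It is nonzero by \cite{GK}: the Baily--Borel boundary is a curve, so $M_\Lambda$ contains a complete subvariety of dimension $d-2$, on which $\lambda$ is ample.
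\end{proof}

On $\X^n_\Lambda$, subscripts denote pull-backs from the factors, and $\Delta_{ij}$, $\Delta_{ijl}$ are the diagonals.

\begin{thm}\label{main}
Let $n\geq0$. If $d\geq14$, then $R^i(\X_\Lambda^n)=0$ for $i>2n+d-2$. If $d\geq16$, then $R^{2n+d-2}(\X^n_\Lambda)$ is one-dimensional, spanned by $\lambda^{d-2}\prod_{i=1}^n c_2(T_f)_i$.
\end{thm}

\begin{proof}
We first deduce the relations of Beauville and Voisin \cite{BV} in families from \cite{PY}; here $\Lambda$ is arbitrary. Write $\equiv$ for equality modulo push-forwards of tautological classes from proper Noether--Lefschetz loci. This relation is preserved by multiplication with tautological classes and by projections between the fibre powers. By \cite[Theorem 1]{PY}, kappa classes of positive degree are $\equiv0$.

Let $H$ be the quasi-polarization and put $o=H^2/\langle H,H\rangle$. By \cite[Theorem 2 and Corollary 4]{PY},
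\begin{gather}
H_1H_2H_3\Delta_{34}+H_1H_3H_4\Delta_{12}\equiv H_1H_2H_3\Delta_{24}+H_1H_2H_4\Delta_{13},\label{wdvv}\\
\Delta_{123}\equiv o_1\Delta_{23}+o_2\Delta_{13}+o_3\Delta_{12}-o_1\Delta_{12}-o_1\Delta_{13}-o_2\Delta_{23}.\label{getzler}
\end{gather}
Multiply \eqref{wdvv} by $H_3H_4$ and project to the first two factors. This gives $H_1\Delta_{12}\equiv H_1o_2+o_1H_2$. Multiplying by $H_1-H_2$, we get $(Ho)_1H_2\equiv H_1(Ho)_2$. Multiplying by $H_2$ and projecting, we get $Ho\equiv0$, and hence $o_1\Delta_{12}\equiv o_1o_2$.

Substitute this in \eqref{getzler} and use the result as a correspondence. For monomials $\alpha,\beta$ of positive degree in the divisor classes and $c_2(T_f)$, we find
\[
\alpha\beta\equiv f_*(\alpha\beta)\,o,\qquad \alpha_1\Delta_{12}\equiv\alpha_1o_2+o_1\alpha_2-f_*(\alpha)\,o_1o_2.
\]
Multiplying \eqref{getzler} by $\Delta_{12}$ and projecting to the third factor gives $c_2(T_f)\equiv24o$.

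From now on we may thus take $o=c_2(T_f)/24$. We also normalize the universal divisor classes by $f_*(L\,o)=0$, which does not change them modulo $\equiv$ and is compatible with base change. Call a product of classes $L_i$, $o_i$ and $\Delta_{ij}$ \emph{standard} if no index occurs twice. The relations above reduce every monomial to standard ones. By induction on the dimension of the base, $R^\bullet(\X_\Lambda^n)$ is spanned by the push-forwards of standard monomials $Q$ on the spaces $\X^n_{\Lambda'}$.

Let such a class have dimension at most $1$ if $d\geq14$, or at most $2$ if $d\geq16$. If $Q$ has $t$ divisor factors, this dimension is at least $t+\dim M_{\Lambda'}$. Let $\Lambda''\subset\Lambda'$ be the saturation of the lattice generated by $\Lambda$ and these $t$ divisors. Then $\dim M_{\Lambda''}\geq d-t$, and $Q$ extends over $M_{\Lambda''}$. By the projection formula, our class vanishes if $[M_{\Lambda'}]=0$ in $\CH^\bullet(M_{\Lambda''})$. This is so by Theorem \ref{points} if $\dim M_{\Lambda'}=0$, and by Theorem \ref{base} if $\dim M_{\Lambda'}=1$.

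If $\dim M_{\Lambda'}=2$, then $Q=o_1\cdots o_n$, and by Theorem \ref{base} the class is a multiple of $\lambda^{d-2}o_1\cdots o_n$. The latter pushes forward to $\lambda^{d-2}\neq0$.
\end{proof}

\begin{cor}
Let $\X\to\F_g$ be the universal quasi-polarized K3 surface. For all $g\geq2$ and $n\geq0$, the tautological Chow ring of $\X^n$ is one-dimensional in degree $2n+17$ and zero in higher degrees.
\end{cor}

\begin{proof}
Take $\Lambda$ of rank one in Theorem \ref{main}.
\end{proof}

\begin{rem}
Proposition \ref{key} is a substitute in the Chow ring for the Hard Lefschetz theorem used in \cite{Pet}. For $e\geq1$ and $d\geq\max(4e+5,2e+12)$, it says that $R^{d-e}(M_\Lambda)=\lambda^{d-2e-1}R^{e+1}(M_\Lambda)$. For example, $R^{16}(\F_g)=\lambda^{12}R^4(\F_g)$.
\end{rem}

\begin{rem}\label{range}
The degree $2n+d-2$ is optimal, but we do not claim this for the bounds on $d$. For curves and $d=9,10$, the only obstacle is the family of theta series in Proposition \ref{theta}, which we can exclude only when $L$ has large unimodular summands. Some restriction beyond $d>3$ is needed in any case. If $d=4$ and $V$ has Witt index one, then the Baily--Borel boundary is finite. So $M_\Lambda$ contains a complete threefold, and $\lambda^3\neq0$.
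\end{rem}

\end{document}
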